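\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{mdef}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\NW}{\mathrm{NW}}

\begin{document}
\title{Premium Drafts: Online Allocation to Subadditive Buyers\\ with Cancellations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the buyback problem for combinatorial auctions. Buyers with
worst-case valuations arrive in adversarial order, and each must be given a
bundle at once. Items may be taken back later, at a cost of $f$ times the value
destroyed. For subadditive valuations on $m$ items, the best competitive ratio
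known to us was $O(\log m)$, even for $f=0$. We remove the dependence on $m$.
With free cancellations we obtain a randomized $(3+\epsilon)$-competitive
algorithm, and no algorithm has a ratio below $2$. For every $f\ge0$ we show
that the optimal ratio is $\Theta(\log(2+f))$, the same order as for a single
item. The algorithms simulate an auction in which a buyer secures a fraction of
the value of any bundle in one move, whatever happens afterwards, following the
analysis of draft auctions by Devanur, Morgenstern and Syrgkanis. The new
ingredient is a random bid that pays for itself: it is the minimum of two
independent copies of the competition, and the premiums it earns on lost items
cover the payments for won items.
\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that a seller receives requests for bundles of items one at a time and
must answer each on the spot. If she knows nothing about future requests and
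her answers are final, she can guarantee no fixed fraction of the optimal
welfare, even with one item. A standard remedy is to allow \emph{cancellations}:
she may take items back from earlier buyers, provided that she compensates
them. This model is well understood for one item, for matroids and for
matchings. We determine its power, up to a constant factor, for the class of all
subadditive valuations.

An \emph{instance} has a set $[m]$ of items and a sequence of buyers
$1,\dots,n$, where $n$ is not known in advance. Buyer $i$ has a monotone
valuation $v_i:2^{[m]}\to\reals_+$ with $v_i(\emptyset)=0$. It is
{\bf subadditive} if $v_i(S\cup S')\le v_i(S)+v_i(S')$ for all $S,S'$. When
buyer $i$ arrives, the algorithm learns $v_i$ and gives her a set $I_i$. Items
of $I_i$ that are held by earlier buyers are taken from them and never returned.
Buyer $i$ thus ends with $J_i=I_i\setminus\bigcup_{k>i}I_k$. Given a
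\emph{buyback factor} $f\ge0$, the objective is the \emph{net welfare}
\[
\NW:=\sum_{i}\Big(v_i(J_i)-f\cdot\big(v_i(I_i)-v_i(J_i)\big)\Big).
\]
For $m=1$ this is the {\bf buyback problem} of \cite{BHK09,CFMP09}. The case
$f=0$ is also known as allocation with preemption, reallocation or free
disposal.

\paragraph{Measuring the loss via the competitive ratio.}
Let $\opt$ be the maximum of $\sum_iv_i(S_i)$ over disjoint sets
$S_1,\dots,S_n$. A randomized algorithm is {\bf $\rho$-competitive} if
$\E[\NW]\ge\opt/\rho$ on every instance. The instance is fixed before the
algorithm tosses its coins, so the adversary is oblivious. The algorithm has no
prior and no samples, and the order is not random. As is usual in competitive
analysis, its running time is not restricted.

The ratio depends on the class of valuations. A valuation is \emph{XOS} if it is
a maximum of nonnegative additive functions. For XOS valuations and $f=0$, the
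greedy algorithm of Dobzinski, Nisan and Schapira \cite{DNS10} is
$2$-competitive. Every subadditive valuation is within a factor $O(\log m)$ of
an XOS valuation \cite{Dob07,BR11}, so {\bf the ratio $O(\log m)$} follows for
subadditive buyers. We know of no better bound. This approximation step cannot
be improved \cite{BR11}, and for $f>0$ it gives no control over the value that a
cancellation destroys. The logarithmic loss has been removed offline
\cite{Fei09}, online with independent priors \cite{CC23}, and online with
samples from such priors \cite{CD26}. All of these results use information about
the competition that a buyer is going to face. The question is whether the loss
can be removed without any such information.

\subsection*{Our Contributions}
We answer this question with an algorithm that we call a {\bf premium draft}.
It keeps a price $r_j$ for each item and bids on behalf of the buyers. Its
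parameter is a number $\lambda>0$. For $f=0$ it runs as follows.
\begin{enumerate}
\setlength{\itemsep}{-2pt}
\item Set $r_j=0$ for all $j\in[m]$.
\item For each arriving buyer $i$,
\item \hspace{1cm} Choose a target set $S_i$ that maximizes
  $\lambda v_i(S)-\sum_{j\in S}r_j$.
\item \hspace{1cm} Choose a lottery that \emph{secures} $S_i$
  (Definition~\ref{def:secure}), and draw a bid vector $b_i$ from it.
\item \hspace{1cm} Give buyer $i$ each item on which her bid is positive and
  exceeds all earlier bids.
\item \hspace{1cm} Set $r_j$ to the expected second-highest bid on $j$ under the
  lotteries chosen so far.
\item End For.
\end{enumerate}
The expectation in step 6 ignores the bids that were actually drawn. Later
lotteries therefore do not depend on earlier draws.

\begin{thm}\label{thm:free}
For subadditive valuations, $f=0$ and every $\epsilon>0$, there is a premium
draft that is $(3+\epsilon)$-competitive.
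\end{thm}

For costly cancellations we use a more cautious rule in step 5.

\begin{thm}\label{thm:costly}
For subadditive valuations and every $f\ge0$, there is a premium draft that is
$O(\log(2+f))$-competitive. The implied constant is absolute.
\end{thm}

Both bounds are optimal up to a constant factor.

\begin{thm}\label{thm:lower}
For subadditive valuations and every $f\ge0$, no online algorithm has a
competitive ratio below $\max\{2,\frac12\log_2(1+f)\}$.
\end{thm}

The optimal ratio is thus $\Theta(\log(2+f))$ for all $f$. The logarithmic lower
bound already holds for one item, where it is due to Ashwinkumar and Kleinberg
\cite{AK09}. Arbitrary subadditive valuations on any number of items are
therefore only a constant factor harder than a single item. Since the guarantees
hold instance by instance, they also give prophet inequalities with
cancellations for priors that are unknown and arbitrarily correlated.

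Our proofs adapt the main idea in the analysis of draft auctions by Devanur,
Morgenstern and Syrgkanis \cite{DMS13}. In a sequential auction it is hard to
reason about what follows a bidder's move. They avoid this by letting her obtain
everything she needs in a single round, at prices determined by the history. She
gains a fraction of the value of her target set minus its price, whatever
happens later, and the prices are charged to the revenue. For heterogeneous
items they approximate the valuation by an additive one and keep one bucket of
items of similar value. Each of these two steps loses a factor $\log m$.

In a draft auction one move suffices because a purchase is final. Here a buyer
can lose her items, so we \emph{insure} her instead. In a fictitious auction,
used only for accounting, an outbid buyer receives her own bid as a premium, and
the winner pays twice the second-highest bid. We show that a subadditive buyer
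can then secure nearly a third of the value of any set in one move, with no
additive approximation. Bucketing reappears for $f>0$. We apply it to bids
rather than values, and cyclically, so that the number of buckets depends only
on $f$.

\paragraph{Illustrative example.}
Take the first buyer, and suppose that she values a single item at $a$ and bids
$a/3$. If she is outbid, she receives $a/3$. If she wins, she pays at most
$2a/3$. In both cases she has secured $a/3$.

For subadditive valuations a fixed bid does not suffice. We use the set cover
example from \cite{BR11}. The items are the nonzero vectors of $\mathbb F_2^d$,
and $v(S)$ is the least number of sets $H_u=\{j:u\cdot j=1\}$ that cover $S$.
Then $v([m])=d=\log_2(m+1)$. For any bid vector, some $H_u$ carries at least half
of the total bid, by averaging over $u$. A later buyer can match the bid on $H_u$
and exceed it elsewhere. The first buyer is left with value at most $1$, and she
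pays at least as much as she receives. So no fixed bid secures more than $1$. We
will see that a lottery secures almost $d/3$.

\paragraph{Related work.}
The buyback problem was introduced by Babaioff, Hartline and Kleinberg
\cite{BHK09} and by Constantin et al.\ \cite{CFMP09}. Ashwinkumar and Kleinberg
\cite{AK09} found the optimal randomized ratio for one item and for matroids. We
borrow their use of a randomly shifted geometric scale. Later work treats matroid
intersections \cite{Ash11}, matchings \cite{EFN23} and Bayesian arrivals
\cite{ENNV24}. With $f=0$ and unit-demand buyers, our problem is edge-weighted
online matching with free disposal \cite{FKMMP09,FHTZ20}.

For subadditive buyers, Feige \cite{Fei09} gave an offline $2$-approximation.
With independent priors and final decisions, an $O(\log\log m)$ ratio
\cite{DKL20} was improved to $6$ by Correa and Cristi \cite{CC23}, who resolve
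conflicts by random scores. Their result was made efficient by MacRury et al.\
\cite{MNPSSS26} and improved to $4$ by Kroll et al.\ \cite{KMRS26}. The idea of
bidding an independent copy of the competition goes back to Feldman, Fu, Gravin
and Lucier \cite{FFGL13}.

The work closest to ours is the single-sample prophet inequality of Chawla and
Dang \cite{CD26}. They apply the minimax theorem to the argument of
\cite{FFGL13} and obtain one score distribution that works against every price
vector. We use the minimax theorem in the same way. They report that their
lemma arose from work on online allocation with reallocation. Its guarantee
charges a buyer the highest competing score on every item of her bundle, and
they use samples to limit how often an item is charged. With adversarial
arrivals, one late high score could be charged to many earlier buyers. Our
charge for a lost item is the buyer's \emph{own} bid, and these charges
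telescope.

Premiums for losing bidders appear in the Amsterdam auction \cite{GO04}. The
accounting by utilities and revenue is that of the smoothness framework
\cite{Rou09,ST13}, on which \cite{DMS13} also builds.

\section{Preliminaries and Notation}\label{sec:prelims}

For a vector $r$ we write $r(S)=\sum_{j\in S}r_j$. The maximum of an empty set of
bids is $0$. Given bid vectors $b_1,\dots,b_n\in\reals_+^m$, the \emph{past} and
the \emph{future} of buyer $i$ are the vectors $x_i$ and $y_i$ with
\[
x_{ij}=\max_{k<i}b_{kj},\qquad y_{ij}=\max_{k>i}b_{kj}.
\]
We drop the index $i$ when we discuss a single buyer, and we write
$p_j=\max\{x_j,y_j\}$. The buyer \emph{wins} item $j$ if $b_j>x_j$ and
$b_j\ge y_j$. Thus the earliest highest bid wins, provided that it is positive.
Let $W(b,x,y)$ be the set of items she wins. Her \emph{transfer} is
\[
T(b,x,y)=\sum_jT_j,\qquad
T_j=\begin{cases}-2p_j&\text{if she wins }j,\\ b_j&\text{otherwise.}\end{cases}
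\]
A zero bid has zero transfer. Transfers are never paid and are not part of
$\NW$.

To treat both algorithms together, we let a \emph{move} be a pair $a=(b,A)$. Here
$b$ is a bid vector and $A\subseteq[m]$ is a set of items that the buyer is
willing to take. An \emph{assignment rule} determines $I_i$ from the moves
$a_1,\dots,a_i$, possibly using coins of its own. A function $g$ is a \emph{gain
bound} for the rule if, for every list of moves and every $i$,
\[
\E\big[(1+f)\,v_i(J_i)-f\,v_i(I_i)\big]\ \ge\ g_{v_i}(a_i,x_i,y_i),
\]
where the expectation is over the coins of the rule. The rule in step 5 ignores
$A$ and leaves each buyer with the items she wins. For $f=0$ it has the gain
bound
\begin{equation}\label{eq:freegain}
g_v(a,x,y)=v\big(W(b,x,y)\big).
\end{equation}

\begin{mdef}[Securing Lottery]\label{def:secure}
Fix a gain bound $g$, a valuation $v$, a set $S$ and a finitely supported
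distribution of the past $x$. A \emph{lottery} for $S$ is a finitely supported
distribution over moves whose bids vanish outside $S$. It
\emph{$\lambda$-secures} $S$ if
\[
\E\big[g_v(a,x,y)+T(b,x,y)\big]\ \ge\ \lambda\,v(S)
\qquad\text{for every }y\in\reals_+^m,
\]
where $a=(b,A)$ is drawn from the lottery independently of $x$. The valuation
$v$ is \emph{$\lambda$-securable} if such a lottery exists for every $S$ and
every finitely supported distribution of $x$.
\end{mdef}

In step 4 of the premium draft, the distribution of $x$ is the one induced by
independent draws from the earlier lotteries. The choices in steps 3 and 4 follow
a fixed deterministic rule. Hence, on a fixed instance, {\bf all prices, target
sets and lotteries are deterministic, and the moves $a_1,\dots,a_n$ are
independent}.

We use the following standard form of the minimax theorem.

\begin{lem}\label{lem:minimax}
Let $\mathcal A$ be a finite set, let $\mathcal Y$ be a nonempty set, and let
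$\Phi:\mathcal A\times\mathcal Y\to\reals$. Suppose that for every finitely
supported random $y\in\mathcal Y$ there is an independent random $a\in\mathcal A$
with $\E[\Phi(a,y)]\ge\gamma$. Then a single distribution of $a$ satisfies
$\E[\Phi(a,y)]\ge\gamma$ for every fixed $y\in\mathcal Y$. (proof in
Appendix~\ref{app:minimax})
\end{lem}

\section{Competitive Ratio Upper Bounds}\label{sec:upper}

We first reduce the competitive ratio to a statement about one buyer. The
reduction rests on the fact that prices and winners' payments cover all the
premiums, with a surplus equal to the final price.

\begin{lem}[Budget Lemma]\label{lem:budget}
Fix an item $j$ and bids $b_{1j},\dots,b_{nj}$. Let $q_i$ be the second highest
of the first $i$ bids, with $q_0=q_1=0$. The buyers' transfers on item $j$
satisfy
\[
\sum_iT_{ij}\ \le\ \sum_{i:\,b_{ij}>0}q_{i-1}\ -\ q_n .
\]
\end{lem}
\begin{proof}
Let $D_i$ be the sum of the first $i$ bids minus their maximum. The losers
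receive $D_n$ in total and the winner pays $2q_n$, so $\sum_iT_{ij}=D_n-2q_n$.
The increment $D_i-D_{i-1}=\min\{b_{ij},x_{ij}\}$ is at most $q_i$, and it is
zero if $b_{ij}=0$. Since $q_i$ is nondecreasing,
\[
D_n\ \le\sum_{i:\,b_{ij}>0}q_i\ \le\sum_{i:\,b_{ij}>0}q_{i-1}
+\sum_{i=1}^n(q_i-q_{i-1})\ =\sum_{i:\,b_{ij}>0}q_{i-1}+q_n. \qedhere
\]
\end{proof}

\begin{thm}\label{thm:reduction}
Fix an assignment rule and a gain bound for it. If every valuation is
$\lambda$-securable, then the premium draft with this rule and parameter
$\lambda$ satisfies $\E[\NW]\ge\lambda\,\opt$.
\end{thm}
\begin{proof}
Let $r^i$ be the price vector when buyer $i$ arrives, and let $r^{n+1}$ be the
final one. Prices never decrease. Buyer $i$ bids only on the deterministic set
$S_i$. Taking expectations in Lemma~\ref{lem:budget} and summing over the items
gives
\[
\sum_i\E\big[T(b_i,x_i,y_i)\big]\ \le\ \sum_ir^i(S_i)-r^{n+1}([m]).
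\]
The variables $a_i$, $x_i$ and $y_i$ are independent. We may therefore condition
on $y_i$ and apply Definition~\ref{def:secure}, which gives
\[
\E\big[g_{v_i}(a_i,x_i,y_i)\big]\ \ge\ \lambda v_i(S_i)-\E\big[T(b_i,x_i,y_i)\big].
\]
Let $S_1^*,\dots,S_n^*$ be an optimal allocation. We sum over $i$ and use the
choice of $S_i$ in step 3:
\begin{align*}
\E[\NW]&\ge\sum_i\big(\lambda v_i(S_i)-r^i(S_i)\big)+r^{n+1}([m])\\
&\ge\sum_i\big(\lambda v_i(S_i^*)-r^{n+1}(S_i^*)\big)+r^{n+1}([m])
\ \ge\ \lambda\,\opt .
\end{align*}
The last step holds because the sets $S_i^*$ are disjoint.
\end{proof}

As a warm-up we consider XOS valuations, for which no randomness is needed.

\begin{obs}\label{obs:xos}
For the gain bound \eqref{eq:freegain}, every XOS valuation is
$\frac13$-securable.
\end{obs}
\begin{proof}
Take an additive function $w\le v$ with $w(S)=v(S)$, and bid $b_j=w_j/3$ on $S$.
Then $v(W)\ge w(W)$. A won item contributes $w_j-2p_j\ge w_j/3$, and a lost item
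of $S$ contributes $b_j=w_j/3$.
\end{proof}

\subsection{Securing subadditive valuations}\label{sec:core}

A subadditive valuation assigns no meaningful value to an individual item, so a
buyer cannot be insured item by item. We instead make her transfers balance on
their own. By Lemma~\ref{lem:minimax} we may assume that she knows the
distribution of her competition. Suppose that she draws two independent copies of
it and bids their minimum on each item. Including the real competition, there are
three exchangeable vectors. She wins the items on which the real vector is the
lowest, and these are worth at least a third of the target set in expectation.

Now let $\nu$ be the lowest of the three numbers on a given item. With
probability $1/3$ she wins and pays $2\nu$. With probability $2/3$ she bids
$\nu$, loses, and receives $\nu$. Her expected transfer is zero. The following
lemma makes this precise, accounting for ties and for a cap on the bids.

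\begin{lem}[Core Lemma]\label{lem:core}
For the gain bound \eqref{eq:freegain} and every $\delta>0$, every subadditive
valuation is $(\frac13-\delta)$-securable.
\end{lem}

We define the bid for any number $k\ge2$ of copies, because
Section~\ref{sec:extension} needs $k=3$. Fix a subadditive $v$, a set $S$, a step
$\eta>0$ and a cap $H>0$ that is a multiple of $\eta$. Bids will lie in
$\Gamma=\{0,\eta,\dots,H\}$. Let $(x,y)$ be a finitely supported random pair.

For $j\in S$, the \emph{threshold} $t_j$ is the least bid in $\Gamma$ that wins
$j$ against $(x,y)$, or $H+\eta$ if there is none. Thus $t_j\ge\eta$, and a bid
$b_j\in\Gamma$ wins if and only if $b_j\ge t_j$. Moreover $t_j\ge p_j$ whenever
$t_j\le H$.

\begin{mdef}[Core Bid]\label{def:core}
Draw independent copies $t^1,\dots,t^k$ of the vector $t$, and an independent
uniformly random ranking of the indices $0,1,\dots,k$. For $j\in S$ let
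$\mu_j=\min_{1\le h\le k}t^h_j$. The \emph{core bid of order $k$} is
\[
b_j=\begin{cases}
\mu_j&\text{if $\mu_j\le H$ and $0$ is ranked ahead of every $h\ge1$ with }
t^h_j=\mu_j,\\
\mu_j-\eta&\text{otherwise,}
\end{cases}
\]
and $b_j=0$ for $j\notin S$.
\end{mdef}

The core bid has entries in $\Gamma$ and is independent of $(x,y)$. For the
analysis, put $t^0=t$ and $\nu_j=\min_{0\le h\le k}t^h_j$. The \emph{owner} of
$j$ is the best-ranked index that attains $\nu_j$. We have the following two
cases.

\begin{description}
\item[Case 1: $\nu_j\le H$.] The buyer wins $j$ if and only if $0$ owns $j$.
If $t^0_j<\mu_j$, then $b_j\ge\mu_j-\eta\ge t^0_j$ and she wins. If
$t^0_j>\mu_j$, then $b_j\le\mu_j<t^0_j$ and she loses. If $t_j^0=\mu_j$, then she
wins exactly when $0$ is ranked ahead of the other minimizers.
\item[Case 2: $\nu_j=H+\eta$.] The buyer bids $H$ and loses.
\end{description}

The $k+1$ pairs $(t^h,\text{rank of }h)$ are exchangeable, and $\nu_j$ is a
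symmetric function of them. Conditional on $\nu_j$, the owner of $j$ is therefore
uniform on $\{0,\dots,k\}$. The Core Lemma will follow from
Lemmas~\ref{lem:value} and~\ref{lem:money}.

\begin{lem}\label{lem:value}
The core bid of order $k$ satisfies
\[
\E\big[v(W(b,x,y))\big]\ \ge\ \frac{v(S)}{k+1}-v(S)\sum_{j\in S}\Pr[\nu_j>H].
\]
\end{lem}
\begin{proof}
Let $O_h$ be the set of items owned by $h$. The sets $O_0,\dots,O_k$ partition
$S$ and are identically distributed. Subadditivity gives
$\E[v(O_0)]\ge v(S)/(k+1)$. The buyer wins every $j\in O_0$ with $\nu_j\le H$.
Removing any other item $j$ from $O_0$ lowers the value by at most
$v(\{j\})\le v(S)$.
\end{proof}

\begin{lem}\label{lem:money}
The core bid of order $k$ satisfies, for every $j\in S$,
\[
\E[T_j]\ \ge\ \frac{k-2}{k+1}\,\E\big[\nu_j\mathbf 1\{\nu_j\le H\}\big]
+H\Pr[\nu_j>H]-\eta .
\]
\end{lem}
\begin{proof}
Condition on $\nu_j$. In Case 2 we have $T_j=H$. In Case 1, index $0$ owns $j$
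with probability $1/(k+1)$, and then $T_j=-2p_j\ge-2t^0_j=-2\nu_j$. Otherwise
$\mu_j=\nu_j$ and the buyer loses, so $T_j=b_j\ge\nu_j-\eta$. The conditional
expectation in Case 1 is thus at least
\[
\frac{k(\nu_j-\eta)-2\nu_j}{k+1}\ \ge\ \frac{k-2}{k+1}\,\nu_j-\eta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Fix $S$ and the distribution of $x$. If $v(S)=0$, the zero bid secures $S$.
Otherwise take $H=v(S)$ and $\eta=v(S)/\lceil m/\delta\rceil$. Let $\mathcal A$
be the finite set of moves with bids in $\Gamma$ that vanish outside $S$. For
$y\in\reals_+^m$ put
\[
\Phi(a,y)=\E_x\big[v(W(b,x,y))+T(b,x,y)\big].
\]
Given a finitely supported random $y$, taken independent of $x$, use the core bid
of order $2$. When we add Lemmas~\ref{lem:value} and~\ref{lem:money}, the terms
with $\Pr[\nu_j>H]$ cancel. Hence
\[
\E[\Phi(a,y)]\ \ge\ \frac{v(S)}3-\eta m\ \ge\ \Big(\frac13-\delta\Big)v(S).
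\]
Lemma~\ref{lem:minimax} now gives one lottery with this guarantee for every $y$.
\end{proof}

Theorem~\ref{thm:free} follows from Lemma~\ref{lem:core} and
Theorem~\ref{thm:reduction}, with $\frac13-\delta=\frac1{3+\epsilon}$.

\subsection{Extension to costly cancellations}\label{sec:extension}

When $f$ is large, a buyer must keep almost all of the value she is first given.
For one item it suffices to cancel only in favor of a much higher bid. For a
subadditive buyer this is not enough, because the loss of very few items can
destroy a constant fraction of her value.

We add two ideas. First, the buyer simulates several futures and declines the
items she would lose in them. The real future is then one more step in a
decreasing sequence of sets, and a random step of that sequence destroys little
value. Second, she sometimes \emph{speculates}: she places a core bid of order $3$
and takes no items. This earns a positive transfer, which pays for the higher
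bids that the first idea requires.

Set
\[
\ell=\lceil\log_2(2+f)\rceil,\qquad K=2^{2\ell+8},\qquad L=8\ell+33,\qquad
F=2^{L-1}=K^4 .
\]
We have $f\le2^\ell$ and $2^{\ell+8}\ge8L$ for all $\ell\ge1$, so $K\ge8fL$.

\paragraph{The assignment rule.}
The \emph{bucket} of a positive bid $b_j$ is $\lfloor\log_2b_j\rfloor$ modulo
$L$. For a move $a=(b,A)$ and a bucket $c$, define
\begin{align*}
I(c)&=\{j\in A:\ b_j>0,\ b_j\ge2x_j,\ \text{and $b_j$ is in bucket $c$}\},\\
J(c)&=\{j\in I(c):\ y_j\le Fb_j\}.
\end{align*}
The rule draws one uniformly random bucket $c$ at the start, independently of
everything else. It gives each arriving buyer her set $I(c)$.

\begin{lem}\label{lem:gain}
This rule has the gain bound
\begin{equation}\label{eq:costlygain}
g_v(a,x,y)=\E_c\Big[v(J(c))-f\cdot\big(v(I(c))-v(J(c))\big)\Big].
\end{equation}
\end{lem}
\begin{proof}
Suppose that item $j$ is given to buyer $i$ and later to buyer $i'$. Then
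$b_{i'j}\ge2b_{ij}$, and both bids are in bucket $c$. Hence
$\lfloor\log_2b_{i'j}\rfloor\ge\lfloor\log_2b_{ij}\rfloor+L$, which implies
$b_{i'j}>Fb_{ij}$. So buyer $i$ keeps all of her set $J(c)$, and the claim follows
from the monotonicity of $v_i$.
\end{proof}

\begin{lem}[Extension Lemma]\label{lem:extension}
For the gain bound \eqref{eq:costlygain}, every subadditive valuation is
$\frac1{3000L}$-securable.
\end{lem}

To prove the lemma, fix $v$, $S$ and the distribution of $x$, and write $V=v(S)$.
If $V=0$, the move $(0,\emptyset)$ secures $S$, so assume $V>0$. Take
\[
H=FV,\qquad \eta=\frac{V}{40000\,mL}.
\]
We consider the finitely many moves with bids in $\Gamma=\{0,\eta,\dots,H\}$ that
vanish outside $S$. By Lemma~\ref{lem:minimax} it suffices to respond to a given
finitely supported random $y$ that is \emph{independent of $x$}. Let
\[
G_j(s)=\Pr[p_j>s],\qquad Q=\sum_{j\in S}\int_0^HG_j(s)^4\,ds .
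\]
We describe two random moves. The first earns a multiple of $Q$. The second earns
value at the expense of a multiple of $Q$.

\paragraph{The speculative move.}
The buyer takes $A=\emptyset$ and places the core bid of order $3$.

\begin{lem}\label{lem:speculative}
The speculative move satisfies $\E[g_v+T]\ge Q/4-\eta m$.
\end{lem}
\begin{proof}
Since $A=\emptyset$, we have $g_v=0$. Lemma~\ref{lem:money} with $k=3$ gives
$\E[T_j]\ge\frac14\E[\min\{\nu_j,H\}]-\eta$. We have $t_j\ge\min\{p_j,H\}$, and
$\nu_j$ is the minimum of four independent copies of $t_j$. Therefore
$\E[\min\{\nu_j,H\}]\ge\int_0^HG_j(s)^4\,ds$. Summing over $j\in S$ proves the
lemma.
\end{proof}

\paragraph{The serious move.}
The buyer draws independent copies $y^1,\dots,y^K$ of $y$. For $j\in S$ define the
\emph{padded price}
\[
z_j=\min\Big\{V,\ \max\big\{p_j,\ y^1_j/F,\ \dots,\ y^K_j/F\big\}\Big\}.
\]
She does not know $z$, but she can sample from its distribution. She draws three
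copies $z^1,z^2,z^3$, each computed from its own fresh copy of
$(x,y,y^1,\dots,y^K)$. For $j\in S$ she sets $w_j=\min\{z^1_j,z^2_j,z^3_j\}$ and
bids the least multiple $b_j$ of $\eta$ that is strictly greater than $2w_j$.
Thus
\[
2w_j<b_j\le2w_j+\eta\le2V+\eta\le H .
\]
Finally, she draws $\kappa$ uniformly from $\{0,\dots,K-1\}$ and takes
$A=A_\kappa$, where
\[
A_h=\{j\in S:\ y^1_j,\dots,y^h_j\le Fb_j\},\qquad h=0,\dots,K .
\]
The move $(b,A)$ is independent of $(x,y)$.

Let $\zeta_j=\min\{z_j,w_j\}$, which is the minimum of four independent copies of
$z_j$, and let $R=\sum_{j\in S}\E[\zeta_j]$.

\begin{lem}\label{lem:serious}
The serious move satisfies $\E[g_v+T]\ge\frac V{8L}-5R-2\eta m$.
\end{lem}
\begin{proof}
We bound three quantities in turn.

\emph{Destroyed value.} Let $I^h$ be the set $I(c)$ obtained with $A=A_h$, so that
$S\supseteq I^0\supseteq\dots\supseteq I^K$. The vectors $y$ and $y^{h+1}$ have
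the same distribution, and each is independent of $(x,b,c,y^1,\dots,y^h)$.
Conditional on $\kappa=h$, the set $J(c)$ therefore has the distribution of
$I^{h+1}$. Hence
\[
\E\big[v(I(c))-v(J(c))\big]
=\frac1K\sum_{h=0}^{K-1}\big(\E[v(I^h)]-\E[v(I^{h+1})]\big)\ \le\ \frac VK .
\]
Since $K\ge8fL$, the expected buyback cost is at most $V/(8L)$.

\emph{Retained value.} Let $O=\{j\in S:z_j\le w_j\}$. Each of the four vectors
$z,z^1,z^2,z^3$ determines the set of items on which it is weakly the lowest.
These four sets cover $S$, and each is distributed as $O$. So $\E[v(O)]\ge V/4$.

Let $O'=\{j\in O:z_j<V\}$. An item of $O\setminus O'$ has $\zeta_j=V$, and
$V\Pr[\zeta_j=V]\le\E[\zeta_j]$. Removing one item lowers the value by at most
$V$, so $\E[v(O')]\ge V/4-R$.

For $j\in O'$ we have $p_j\le z_j$, and $y^h_j\le Fz_j$ for all $h$, and
$b_j>2z_j$. Consequently $j\in A$, $b_j>2x_j$ and $y_j\le Fb_j$. Thus $j\in J(c)$
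when $c$ is the bucket of $b_j$. The $L$ sets $J(c)$ therefore cover $O'$, and
subadditivity gives
\[
\E[v(J(c))]\ \ge\ \frac1L\,\E[v(O')]\ \ge\ \frac V{4L}-R .
\]

\emph{Transfer.} A lost item has a nonnegative transfer. Suppose that the buyer
wins $j$. Then $p_j\le b_j\le2w_j+\eta$. We also have $p_j\le2z_j+\eta$. Indeed,
if $p_j\le V$ then $p_j\le z_j$, and otherwise $z_j=V$ and
$p_j\le b_j\le2V+\eta$. Hence $T_j\ge-4\zeta_j-2\eta$ in all cases, and
$\E[T]\ge-4R-2\eta m$.

Combining the three bounds proves the lemma.
\end{proof}

\begin{lem}\label{lem:padding}
$R\le16Q$.
\end{lem}
\begin{proof}
Since $y_j\le p_j$, a union bound gives $\Pr[z_j>s]\le G_j(s)+KG_j(Fs)$. We use
the inequality $(\alpha+\beta)^4\le8\alpha^4+8\beta^4$, together with $F=K^4$ and
$H=FV$:
\begin{align*}
\E[\zeta_j]=\int_0^V\Pr[z_j>s]^4\,ds
&\le8\int_0^VG_j(s)^4\,ds+8K^4\int_0^VG_j(Fs)^4\,ds\\
&=8\int_0^VG_j(s)^4\,ds+\frac{8K^4}F\int_0^HG_j(s)^4\,ds
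\ \le\ 16\int_0^HG_j(s)^4\,ds .
\end{align*}
Summing over $j\in S$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extension}]
Make the serious move with probability $1/321$, and the speculative move
otherwise. By Lemmas~\ref{lem:speculative}, \ref{lem:serious}
and~\ref{lem:padding},
\[
\E[g_v+T]\ \ge\ \frac1{321}\Big(\frac V{8L}-80Q\Big)+\frac{320}{321}\cdot\frac Q4
-2\eta m\ =\ \frac V{2568L}-\frac V{20000L}\ \ge\ \frac V{3000L}.
\]
Lemma~\ref{lem:minimax}, applied to $\Phi(a,y)=\E_x[g_v(a,x,y)+T(b,x,y)]$, gives
the securing lottery.
\end{proof}

By Theorem~\ref{thm:reduction}, the premium draft with this rule is
$3000L$-competitive. Since $L=O(\log(2+f))$, this proves
Theorem~\ref{thm:costly}. We have not tried to optimize the constant.

\section{Related Issues and Conclusion}

\paragraph{Why the second-highest bid?}
The greedy algorithm for XOS valuations prices an item at the highest bid, which
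is backed by the holder's value. A core bid has no such backing, since it only
imitates the competition. The second-highest bid is backed by the winner's
payment. The factor $2$ in that payment is what Lemma~\ref{lem:budget} needs:
one half pays the premiums that earlier prices do not cover, and the other half
covers the final price. Recovering this payment takes two copies of the
competition, which is where the ratio $3$ comes from.

\paragraph{Why an oblivious adversary?}
A securing lottery works against every future that is independent of its draw. It
need not work against a future that reacts to the draw. This is also why step 6
uses expected bids. For large $f$ the restriction is necessary. Even with one
item, deterministic algorithms have ratio $\Theta(f)$ \cite{BHK09,CFMP09}, and
randomization does not help against an adaptive offline adversary \cite{AK09}. We
do not know whether a deterministic algorithm has a constant ratio for
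subadditive buyers when $f=0$.

\paragraph{Running time.}
We find a securing lottery by solving a zero-sum game with exponentially many
moves, and we make no claim of polynomial running time. Chawla and Dang
\cite{CD26} show that constructing their score generator requires exponentially
many value and demand queries in general. We do not know whether a different
algorithm for our problem attains a constant ratio with polynomially many such
queries.

\paragraph{Other open problems.}
We have determined the optimal ratio only up to a constant factor. For $f=0$ it
lies between $2$ and $3$. Theorem~\ref{thm:reduction} with the gain bound
\eqref{eq:freegain} cannot give less than $3$: a first buyer who values one item
at $a$ secures at most $a/3$ against the future $y=a/3$. For large $f$, it would be
interesting to know whether subadditive buyers have the same leading constant as a
single item.

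\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:minimax}}\label{app:minimax}
Let $C\subseteq\reals^{\mathcal A}$ be the convex hull of the vectors
$\Phi(\cdot,y)$ for $y\in\mathcal Y$. A point of $C$ is the payoff vector against a
finitely supported random $y$. By assumption, one of its coordinates is at least
$\gamma$. So $C$ is disjoint from the open convex set
$U=\{u:u_a<\gamma\text{ for all }a\}$. There is thus a nonzero $\sigma$ with
$\sigma\cdot u\le\sigma\cdot u'$ for all $u\in U$ and $u'\in C$. Since $U$ is
unbounded below in every coordinate, $\sigma\ge0$. Scale $\sigma$ to be a
probability vector. Then $\sup_{u\in U}\sigma\cdot u=\gamma$, and hence
$\sigma\cdot\Phi(\cdot,y)\ge\gamma$ for every $y$. \qed

\subsection{Lower Bounds: Proof of Theorem~\ref{thm:lower}}
In each of the next two lemmas we give a random instance and bound the expected net
welfare of every deterministic algorithm. By averaging, the same bound holds for
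randomized algorithms.

The first instance uses the two-valued valuations of \cite{DNS10} with random
options. Kroll et al.\ \cite[Theorem 1.4]{KMRS26} use a construction of this kind
when decisions are final. We check that cancellations do not help.

\begin{lem}\label{lem:two}
For every $f\ge0$, no algorithm has a competitive ratio below $2$.
\end{lem}
\begin{proof}
Net welfare is nonincreasing in $f$, so take $f=0$. The items are the points of
$[n]^d$. Let $B_{i,s}$ be the set of points whose $s$-th coordinate is $i$. Buyer
$i$ has a random set $D_i\subseteq[d]$ that contains each index independently with
probability $n^{-2}$. Her value is $2$ for a set that contains $B_{i,s}$ for some
$s\in D_i$, and $1$ for any other nonempty set. This valuation is monotone and
subadditive.

If $d$ is large enough, then with probability at least $1-1/n$ some index $s$ lies
in every $D_i$. The sets $B_{1,s},\dots,B_{n,s}$ are disjoint, so
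$\E[\opt]\ge2n-2$.

Call a buyer \emph{rich} while her current set has value $2$. The sets $B_{i,s}$
and $B_{i',s'}$ intersect whenever $s\ne s'$. So when two or more buyers are rich,
a unique index $s$ accounts for all of them. Suppose that three buyers are rich at
the end, and let $i$ be the last of the three. The other two were rich when $i$
arrived. Their common index $s$ was therefore determined before $D_i$ was revealed,
and we must have $s\in D_i$. For each $i$ this has probability at most $n^{-2}$.

Hence more than two buyers end rich with probability at most $1/n$, and
$\E[\NW]\le n+3$. The ratio is at least $(2n-2)/(n+3)$, which tends to $2$.
\end{proof}

The second bound is a weak form of the result of \cite{AK09}. We include a short
proof for completeness.

\begin{lem}\label{lem:log}
For $f>0$ and a single item, no algorithm has a competitive ratio below
$\frac12\log_2(1+f)$.
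\end{lem}
\begin{proof}
Buyers $0,1,\dots,n$ have values $2^0,2^1,\dots,2^n$. After each buyer other than
buyer $n$, the sequence stops with probability $1/2$. So buyer $i$ appears with
probability $2^{-i}$, and $\E[\opt]=n/2+1$.

A deterministic algorithm is described by the buyers $i_1<i_2<\cdots$ to whom it
gives the item if they appear. The first of them adds $1$ to $\E[\NW]$. For
$h\ge2$, buyer $i_h$ adds
\[
2^{-i_h}\big(2^{i_h}-(1+f)2^{i_{h-1}}\big)=1-(1+f)\,2^{-(i_h-i_{h-1})}.
\]
This is at most $1$, and it is positive only if $i_h-i_{h-1}>\log_2(1+f)$. Hence
$\E[\NW]\le1+n/\log_2(1+f)$. Letting $n$ tend to infinity proves the lemma.
\end{proof}

Lemmas~\ref{lem:two} and~\ref{lem:log} together give Theorem~\ref{thm:lower}.

\end{document}
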